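\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsfonts,amsthm,hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{thm}{Theorem}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Fp}{{\mathbb F}_p}
\newcommand{\Fq}{{\mathbb F}_q}
\newcommand{\FF}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\WW}{\mathcal W}
\newcommand{\AAA}{\mathbb A}
\newcommand{\Sw}{\operatorname{Swan}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Fr}{\operatorname{Fr}}

\title{Polynomials whose Airy sheaf has finite monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every prime $p$, we determine all polynomials $f$ over $\overline{\mathbb F}_p$ for which the $\ell$-adic sheaf attached to the sums $t\mapsto\sum_x\psi(f(x)+tx)$ has finite monodromy. The list contains two families with no monomial counterpart, one in characteristic $3$ and one in characteristic $2$, related to the groups $6.\mathrm{Suz}$ and $2.\mathrm{Co}_1$.
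\end{abstract}

\maketitle

\section{Introduction}

Let $\F$ be an algebraic closure of $\Fp$, let $\ell\neq p$ be a prime and $\psi$ a non-trivial additive character of $\Fp$. If $f\in\F[x]$ has degree $d\geq2$ prime to $p$, the Fourier transform of the Artin--Schreier sheaf $\LL_{\psi(f)}$ is a smooth $\ell$-adic sheaf $\FF_f$ on $\AAA^1$ of rank $d-1$, the \emph{Airy sheaf} of $f$. Its traces are the sums
$$
-\sum_{x\in\Fq}\psi\bigl(\mathrm{Tr}_{\Fq/\Fp}(f(x)+tx)\bigr).
$$
Its geometric monodromy group is finite exactly when all the curves $y^p-y=f(x)+tx$ are supersingular. We call two polynomials \emph{equivalent} if their difference has the form $h^p-h+cx$, with $h\in\F[x]$ and $c\in\F$. Equivalent polynomials give the same sheaf up to translation.

The infinite monodromy groups of Airy sheaves were described by \v Such \cite{such}. For $f=x^d$, Rojas-Le\'on \cite{rl} expressed finiteness as an inequality between sums of $p$-adic digits, and conjectured its solutions for $p=2$. Katz and Tiep then found the solutions for all $p$ \cite[Theorem 10.2.6]{ktbook}. They also treated the families in which the coefficients of several monomials vary independently \cite[Theorem 11.2.3]{ktbook}. Garc\'ia-Cort\'es and Rojas-Le\'on \cite{gr} dealt with the families $sf(x)+tx$ for $f$ a binomial or of Belyi type. In all these situations the Mellin transform of the sums factors into Gauss sums. This is no longer true for a fixed polynomial $f$, whose monomials can cancel each other's contributions. Some general tools for that case are developed in \cite{ktairy}.

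In this article we solve the problem for every $f$ and every $p$. We prove in Theorem \ref{main} that \emph{$\FF_f$ has finite monodromy if and only if $f$ is equivalent to $g(A(x)+c)$, where $A\neq0$ is an additive polynomial, $c\in\F$, and $g$ is of one of the following types}. The coefficients $a_i,a,b\in\F$ are arbitrary.
\begin{enumerate}
\item[(I)] $\sum_{i\geq0}a_ix^{p^i+1}$.
\item[(II)] $\sum_{i\geq0}a_ix^{(p^i+1)/2}$, with $p$ odd.
\item[(III)] $\sum_{i\text{ odd}}a_ix^{(q^i+1)/(q+1)}$, with $q>1$ a power of $p$.
\item[(IV)] $ax^{13}+bx^3$, with $p=2$.
\item[(V)] $ax^7+bx^2$, with $p=3$.
\item[(VI)] $ax^7$, with $p=5$.
\item[(VII)] $x^2+a(x^3+\epsilon x)^5$, with $p=3$ and $\epsilon^2=-1$.
\item[(VIII)] $x^3+a(x^4+x)^{13}+b(x^4+x)^3$, with $p=2$.
\end{enumerate}

Finiteness was known for types (I)--(VI) \cite{gv,katzrigid,sz,ktbook,krl}. For $a\neq0$, the last two types are equivalent to polynomials of degrees $13$ and $49$, although $x^{13}$ (for $p=3$) and $x^{49}$ (for $p=2$) have infinite monodromy. They lead to the groups $6.\mathrm{Suz}$ and $2.\mathrm{Co}_1$, and can be seen as deformations of the hypergeometric sheaves with these groups found by Katz, Rojas-Le\'on and Tiep \cite{krlt}.

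In sections 2 and 3 we use $p$-adic estimates to prove finiteness for the last two types and to settle some small degrees. In section 4 we show that a finite monodromy group has no non-linear irreducible representation smaller than the given one, and deduce a short list of candidates. This step depends on the classification of finite simple groups and on the tables in \cite{atlas}. In sections 5 and 6 we recover the polynomial from the group.

\section{A numerical criterion}

It will be necessary to work in a slightly larger class of sheaves. We call the sheaves $\LL_{\psi(cx)}$ \emph{linear}. Let $\WW(x)$ be the Artin--Schreier--Witt sheaf attached to the Witt vector $(x,0)$, so that $\WW(x)^p=\LL_{\psi(x)}$. We use the same notation for a rank one sheaf and for its trace function. For $p=2$ we have
\begin{equation}\label{witt}
\WW(x+y)=\WW(x)\WW(y)\psi(xy).
\end{equation}
Let $\mathcal C$ be the class of smooth rank one sheaves on $\AAA^1_\F$ whose $p$-th power is linear. They are the sheaves
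$$
L=\WW(a_0x)\otimes\LL_{\psi(f)},\qquad f=\sum_{p\nmid i}a_ix^i .
$$
We write $d=n+1$ for the Swan conductor of $L$, which is either prime to $p$ or equal to $p$, and assume $d\geq2$. The Fourier transform $\FF_L$ is smooth of rank $n$, with all slopes at infinity equal to $\sigma=d/n$. A linear twist of $L$ translates $\FF_L$, and a translation of $L$ twists $\FF_L$ by a linear sheaf. As in \cite{rl}, $\FF_L$ has finite monodromy if and only if its traces over every field of definition $\Fq$ are divisible by $\sqrt q$ (see \cite[8.14.4]{esde} and \cite[Theorem 2.1]{aknot}).

Put $\Delta_aL=L(x+a)\otimes L^{-1}$. We say that $L$ is \emph{primitive} if $\Delta_aL$ is non-trivial for every $a\neq0$. Equivalently, $\FF_L$ is not isomorphic to any of its non-trivial linear twists.

\begin{lemma}\label{descent}
If $A\neq0$ is additive, $\FF_{A^*L}$ has finite monodromy if and only if $\FF_L$ does. If $\Delta_aL$ is trivial and $a\neq0$, then $L=L_1(x^p-a^{p-1}x)$ for some $L_1\in\mathcal C$ with Swan conductor $1+n/p$.
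\end{lemma}

\begin{proof}
Up to a power of Frobenius, $\FF_{A^*L}$ is the direct image of $\FF_L$ under the adjoint isogeny. This gives the first claim. An invariant character descends along a cyclic cover, so $L_1$ exists, and its conductor is given by the Herbrand function of the cover. Finally $L_1^p$ is linear, because its pull-back is.
\end{proof}

Suppose now that $p\leq3$ and that $\Delta_aL$ is linear and non-trivial for some $a$. Dividing $L$ by a sheaf of conductor $2$ with the same $\Delta_a$ and rescaling $x$, we get
\begin{equation}\label{special}
L=\psi(x^2)L_1(x^3+\epsilon x)\quad(p=3),\qquad L=\WW(\nu x)L_1(x^2+x)\quad(p=2),
\end{equation}
with $\epsilon,\nu\neq0$ and $L_1\in\mathcal C$ of conductor $1+n/p$. Let $A(x)$ be the argument of $L_1$. Every linear sheaf has the form $\psi(tA(x))$. We detect the condition $u=A(x)$ by a sum over $z$ and evaluate the Gauss sum over $x$, using \eqref{witt} if $p=2$. It follows that $\FF_L$ has finite monodromy if and only if all the sums
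\begin{equation}\label{double}
\sum_{u,z\in\Fq}L_1(u)\Theta(z)\psi(uz+tu)
\end{equation}
are divisible by $q$. Here, after a translation of $z$ which removes the linear term,
$$
\Theta=\psi\bigl(\epsilon^3z^4-(1+\epsilon^2)z^2\bigr)\ \ (p=3),\qquad
\Theta=\WW\bigl((\nu^{-1}+\nu^{-2})z\bigr)\psi(\nu^{-4}z^3)\ \ (p=2).
$$

More generally, consider the sum over $\Fq^m$, $m\leq2$, of a product of factors $\psi(a_\mu x^\mu)$ and $\WW(a_\mu x^\mu)$ with $a_\mu\neq0$. We give \emph{weight} $1$ to the monomials of the first kind and $1/p$ to those of the second. Define a graph with vertex set $\mathbb Z_{\geq0}^m$, with one edge $k\to k'$ for each family of integers $n_\mu\geq0$ such that
$$
k+\sum_\mu n_\mu\mu=(p-1,\dots,p-1)+pk'.
$$
The weight of this edge is the total weight of its monomials, counted with multiplicities $n_\mu$. Let $\omega$ be the least mean weight of a closed path, and call an edge \emph{critical} if it lies on a closed path of mean weight $\omega$. Replacing $p$ copies of a monomial by one copy at the next step lowers the weight, so we may always assume $n_\mu<p$. The \emph{critical matrix} $B$ has as its $(k,k')$ entry the sum of $\prod a_\mu^{n_\mu}/n_\mu!$ over the critical edges $k\to k'$.

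The following criterion is a variant of Blache's description of the first slope of an exponential sum (see \cite{blache} and the references there). In it, the coefficients of the factors $\WW$ must be multiplied by a fixed non-zero constant, which will play no role.

\begin{proposition}\label{criterion}
If $\omega\geq m(p-1)/2$, the sum is divisible by $q^{m/2}$ over every field of definition. If $\omega<m(p-1)/2$ and this divisibility holds, then $BB^{(p)}\cdots B^{(p^j)}=0$ for large $j$. In particular, in that case the critical edges cannot form a single cycle.
\end{proposition}

\begin{proof}
The factors have splitting functions $E(\pi\hat a_\mu x^\mu)$, where $E$ is the Artin--Hasse exponential and $\mathrm{ord}_p\pi$ is the weight divided by $p-1$ \cite{lw}. By Dwork's trace formula, the $L$-function is an alternating product of Fredholm determinants. All of them have slopes $\geq1$, except possibly that of the Dwork operator on the series divisible by $x_1\cdots x_m$. In the basis $x_1\cdots x_mx^k$, the matrix of that operator is a sum over the edges of our graph. The coefficients of its determinant are therefore signed sums over families of disjoint closed paths. So its slopes are at least $\omega/(p-1)$, and the terms which attain this bound are those with only critical edges. After scaling, they reduce to $\det(1-TBB^{(p)}\cdots B^{(q/p)})$. The slope $\omega/(p-1)$ occurs unless this polynomial is $1$.
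\end{proof}

A closed path of length $r$ can be pictured as $m$ rows, with positions indexed by $\mathbb Z/r$. A monomial used at step $i$ places the $p$-adic digits of its exponents, as so many \emph{units}, at the positions $i,i+1,\dots$ of the corresponding rows. After carrying, each position holds $p-1$ units. Thus a row with $C$ carries receives $(p-1)(r+C)$ units from the monomials. By repeating the path we may take $r$ large.

\section{Explicit results}

We start with the two finiteness results. When $t=b=0$, the inequalities below are those of \cite{krlt}.

\begin{proposition}\label{exist2}
Let $p=2$ and $L=\WW(x)\psi\bigl(a(x^2+x)^{13}+b(x^2+x)^3\bigr)$. Then $\FF_L$ has finite monodromy.
\end{proposition}

\begin{proof}
The monomials in \eqref{double} are $u^{13},u^3,u,uz,z^3$, and we must show that $\omega\geq1$. On a closed path the vertices $(k,l)$ satisfy $k\leq17$ and $l\leq3$. Define $H(k)$ by
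$$
\begin{array}{c|cccccccccccc}
k&0&1&2&3&4&5&6&7&8&9&10&\geq11\\\hline
H(k)&0&1&2&2&1&3&1&3&2&2&3&4
\end{array}
$$
Consider an edge $(k,l)\to(k',l')$ which uses $w$ monomials divisible by $u$, among them $c$ copies of $uz$, and $e$ copies of $z^3$. Put
$$
s=2w-1+H(k)-H(k'),\qquad s'=2e+c-1+\min(l,2)-\min(l',2).
$$
We claim that $s\geq0$, and that $s=0$ and $c=1$ imply $H(k)=1$. Note that $k+w$ is odd. If $w=0$ then $k'=(k-1)/2$. If $w=1$ then $k'$ is $k/2$, $k/2+1$ or $k/2+6$, and it is $k/2$ when $c=1$. In both cases the claim is read from the table. If $w=2$ then $H(k)\geq1$ and $s\geq H(k)-1$. If $w\geq3$ then $s\geq1$. Similarly, the eight possibilities for $(l,c,e)$ show that $s'\geq0$, and that $s'=0$ and $c=1$ imply $l=0$.

Let $h=H(k)+\min(l,2)$, and let $h'$ be its value at $(k',l')$. Then
$$
2(w+e-1)+h-h'=s+s'-c.
$$
This is at least $-1$, and it equals $-1$ only if $h=1$. Hence $w+e-1\geq\lceil h'/2\rceil-\lceil h/2\rceil$ for every edge. Adding along the path gives $\omega\geq1$.
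\end{proof}

\begin{proposition}\label{exist3}
If $f$ is of type \textup{(VII)}, then $\FF_f$ has finite monodromy.
\end{proposition}

\begin{proof}
The monomials in \eqref{double} are $u^5,z^4,uz,u$. Let $a,b,c,e\leq2$ be their multiplicities in an edge. There are integers $\kappa,\mu\geq0$, the carries, such that
$$
k+2a+c+e=2+3\kappa,\quad k'=a+\kappa,\qquad l+b+c=2+3\mu,\quad l'=b+\mu .
$$
A closed path of length $r$ has weight $2r-\frac12\sum(a-e-2\kappa-2\mu)$, so we must show that this sum is not positive. Put $\lambda=l-1$ if $l\leq2$ and $\lambda=0$ otherwise. If $\mu=0$ then $\lambda+\lambda'+c=0$, and the equalities $\lambda=\lambda'=c=\mu=1$ are incompatible. Therefore
\begin{equation}\label{zrow}
|\lambda-\lambda'|\leq2-c+2\mu,\qquad\text{and}\quad|\lambda+\lambda'+c|\leq2\mu\ \text{ if }c\leq1.
\end{equation}
Let $\phi(k,l)$ be $1+\lambda$, $-\lambda$, $1-\lambda$, $\lambda$ for $k=0,1,2,3$ respectively, and $0$ for $k\geq4$. It suffices to prove that $e+2\mu\geq R$, where $R=\phi(k',l')-\phi(k,l)+a-2\kappa$. If $\kappa\geq2$, or if $\kappa=1$ and $a=0$, then $R\leq0$. The other edges are the following.
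$$
\begin{array}{c|c|c||c|c|c}
k\to k'&c+e&R&k\to k'&c+e&R\\\hline
0\to0&2&\lambda'-\lambda&1\to2&2&\lambda-\lambda'\\
0\to1&0&-\lambda-\lambda'&2\to2&1&\lambda-\lambda'-1\\
1\to0&1&1+\lambda+\lambda'&3\to2&0&-\lambda-\lambda'\\
2\to0&0&\lambda+\lambda'&0\to3&1&\lambda'-\lambda-1\\
0\to2&3&-1-\lambda-\lambda'&1\to3&0&\lambda+\lambda'
\end{array}
$$
For $0\to2$ we have $e\geq1\geq R$. In the remaining cases the inequality follows from \eqref{zrow}.
\end{proof}

We turn to necessary conditions. In the rest of the section we choose $t$ so that the linear term vanishes.

\begin{lemma}\label{leading}
Suppose that $\FF_L$ has finite monodromy, or that the sums \eqref{double} with $L_1=L$ are divisible by $q$.
\begin{enumerate}
\item Let $p=2$. Then $d\neq15$. If $d\leq9$ or $d=13$, then $a_7=a_{11}=0$. If $d=29$, then $a_{15}=a_{23}=0$.
\item Let $p=3$. If $d\leq5$, then $a_0=0$. If $a_0=0$ and $d=7$, then $a_5=0$. If $a_0=0$, $d=13$ and $a_{13}=1$, then $a_8=0$ and $a_{11}a_5^3-a_{11}^4a_7^3=1$.
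\end{enumerate}
\end{lemma}

\begin{proof}
Let $D$ be the largest ratio of digit sum to weight among the monomials of $L$, and suppose $D\geq3$. In one variable, a closed path has mean weight at least $(p-1)/D$. Equality holds exactly when it has no carries and only uses monomials with ratio $D$. So the matrix of these paths must be nilpotent in the sense of Proposition \ref{criterion}. For \eqref{double} the bound is $(p-1)(1/D+1/2)$, and equality also excludes $uz$. The matrix is then tensored with the critical matrix of the quadratic phase $\Theta$, which is not nilpotent, and the conclusion is the same.

Let $p=2$. The monomials $x^7$ and $x^{15}$ each give one cycle. For $d=13$ the only other cycle is $0,5,2,7,3,1$, which uses $x^{11}$ and $x^{13}$. For $d=29$ it is $0,11,5,2,15,7,3,1$, which uses $x^{23}$ and $x^{29}$. When the longer cycle is present, the matrix is invertible. This proves (1).

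Let $p=3$. If $a_0\neq0$ we have a loop at $0$, and for $d=5$ also the cycle $0,1$, so the matrix is invertible. For $d=7$ and $a_5\neq0$ we have the single cycle $0,1,2$. The monomial $x^8$ gives a single cycle too. In the last case, with $a_8=0$, the paths pass in turn through the sets $\{0,5\}$, $\{8,3,1\}$ and $\{2,4\}$. Three steps give the matrix
$$
\begin{pmatrix}-1&a_{11}&a_5\\0&0&1\end{pmatrix}
\begin{pmatrix}1&0\\a_5^3&a_{11}^3\\a_7^3&1\end{pmatrix},
$$
whose determinant is $a_{11}a_5^3-a_{11}^4a_7^3-1$.
\end{proof}

From now on, we describe $L$ up to linear twists and affine changes of $x$.

\begin{proposition}\label{small2}
Let $p=2$ and suppose that $\FF_L$ has finite monodromy.
\begin{enumerate}
\item If $d\leq9$, then $f$ is of type \textup{(I)}.
\item If $d=13$, then $a_0=0$ and $f$ is of type \textup{(IV)}.
\item If $d=25$, $L^2$ is non-trivial and $\Delta_aL=L^2$ for some $a$, then $L$ is as in Proposition \ref{exist2}.
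\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) is contained in Lemma \ref{leading}. Put $L_1=L$ in case (2). In case (3), let $L_1$ be given by \eqref{special} and consider the sums \eqref{double}. By Lemma \ref{leading} and a translation,
$$
L_1=\WW(b_0u)\psi(b_{13}u^{13}+b_5u^5+b_3u^3).
$$
In a closed path of length $r$, let $N_{13},N_5,N_3$ be the numbers of uses of $u^{13},u^5,u^3$, and $N_1$ that of the monomials of degree one in $u$. Let $C$ be the number of carries and $C_u$ the number of those in the row of $u$. The weight is $(mr-\gamma)/2$, where $\gamma=N_{13}-C$.

A monomial $u^{13}$ used at step $i$ occupies $i,i+2,i+3$. Suppose that there is no carry out of these positions. Then they receive no other unit. So the gap $i+1$ can only be filled by a monomial of degree one in $u$, or by $u^5$ used at step $i-1$. Assign each of the other uses of $u^{13}$ to the first of its three positions with a carry. If $j$ is assigned three times, then $j+1$ also has a carry, and it is assigned at most twice. Hence $N_{13}\leq N_1+N_5+3C_u$, strictly if $C_u>0$. Since $r+C_u=3N_{13}+2N_5+2N_3+N_1$, we obtain
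\begin{equation}\label{length}
r\geq4\gamma+N_5.
\end{equation}
Equality holds exactly when there are no carries and the row of $u$ is a concatenation of blocks of two kinds. These are $B_4$, of length $4$, where the gap of $u^{13}$ is filled by a monomial of degree one in $u$, and $B_5$, of length $5$, where it is filled by $u^5$.

If $b_0\neq0$, the critical paths are those made of blocks $B_4$. In case (2) they form a single cycle. In case (3) we have $l\in\{0,1\}$. The row of $z$ contributes the matrix $Y=\left(\begin{smallmatrix}*&\nu^{-4}\\1&0\end{smallmatrix}\right)$ at three steps of each block, and $b_0Y+\left(\begin{smallmatrix}1&0\\0&0\end{smallmatrix}\right)$ at the gap. Both are invertible. So $b_0=0$ in both cases. Part (2) now follows from the theorem of Scholten and Zhu \cite[Theorem 1]{sz} that every supersingular hyperelliptic curve of genus $6$ has an equation $y^2-y=x^{13}+c_3x^3+c_1x$.

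In case (3), $L^2=\psi(\nu x)$ and $\Delta_1L=\psi(\nu^2x)$, so $\nu=1$ and $\Theta=\psi(z^3)$. Suppose $b_5\neq0$. Replacing each $u^5$ by two monomials $u$, the proof of Proposition \ref{exist2} gives $\gamma\leq2N_5$. With \eqref{length} we get $\gamma\leq2r/9$. A block $B_4$ must take $l=1$ to $l=0$, and a block $B_5$ takes $l$ to $1-l$. So equality holds for exactly one cycle, in which the two blocks alternate. This contradicts Proposition \ref{criterion}.
\end{proof}

\begin{proposition}\label{small3}
Let $p=3$ and $d\in\{7,13\}$. Suppose that $\FF_L$ has finite monodromy and that some $\Delta_aL$ is linear and non-trivial. Then $d=13$ and $L=\LL_{\psi(f)}$ with $f$ of type \textup{(VII)}.
\end{proposition}

\begin{proof}
Write $L$ as in \eqref{special}. By Lemma \ref{leading}, $L_1$ has order $3$. So its conductor is $5$, and after a translation $L_1=\psi(b_5u^5+b_2u^2)$. We keep the notation of Proposition \ref{exist3}, and let $a'$ be the multiplicity of $u^2$, so that $k+2a+2a'+c=2+3\kappa$. If $\iota(k)\in\{0,1\}$ is the parity of $k$, then
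$$
2a+a'-4\kappa\leq1+\iota(k')-\iota(k).
$$
Equality holds only for $0\to1$ using $u^5$, for $1\to0$ using $uz$, and for $0\to0$ using $u^2$. Indeed, this is clear if $\kappa=0$. Otherwise the left side is $2-k-\kappa-a'-c\leq1-k$, and equality would force $k=1$, $k'=3$ and $k'$ even.

A closed path has weight $2r-\gamma/2$, where $\gamma=N_5-2C$. Adding the inequalities gives $r\geq2\gamma+N_2$. Equality holds exactly when there are no carries and the row of $u$ is made of blocks $B_1=(u^2)$ and $B_2=(u^5,uz)$.

Suppose $1+\epsilon^2\neq0$. A block $B_2$ takes $l=2$ to $1$ and $l=1$ to $0$, and by means of $z^2$ it takes $l=0$ to $1$. So $\gamma=r/2$ is attained by a single cycle, which is impossible. Thus $\epsilon^2=-1$.

Suppose $b_2\neq0$. Replacing each $u^2$ by two monomials $u$, the proof of Proposition \ref{exist3} gives $\gamma\leq2N_2$, so $\gamma\leq2r/5$. Now $B_2$ takes $l$ to $l-1$ and $B_1$ takes $l$ to $2-l$, with $0\leq l\leq2$. So equality holds only for the cycle $B_1B_2B_2$, again a contradiction.
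\end{proof}

\section{The monodromy in the finite case}

Let $I$ be the inertia group at infinity and $I^y$ its upper numbering filtration. Put $K=\F((1/t))$, and extend the degree in $t$ to $\bar K$. We will use two standard facts (see \cite[Chapter IV]{serre} and \cite{as}).
\begin{enumerate}
\item[(R1)] For rational $y>0$, the group $I^y/I^{y+}$ is killed by $p$ and centralized by wild inertia. Its character group is the line $\F t^y$, with the natural action of tame inertia.
\item[(R2)] An extension of $K$ with breaks $<y$ splits over the disc of points $t(1+\varepsilon)$ with $\deg\varepsilon\leq-y$.
\end{enumerate}
The tame character given by $t^y$ will be called the \emph{character of $y$}. An irreducible representation of $I$ of slope $1$ is a linear twist of one of slope $<1$ \cite[8.5.7]{gkm}. By (R2), irreducible representations of slope $\leq1$ are then invariant under translations.

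Let $V$ be the representation given by $\FF_L$. Write $n=n_0Q$, with $Q$ a power of $p$ and $p\nmid n_0$. Since $\sigma$ has denominator $n$, $V$ is irreducible under $I$, and it remains so modulo any prime other than $p$. It is induced from a representation $V_0$ of the group $I_0$ of $K(t^{1/n_0})$. The $n_0$ conjugates of $V_0$ are irreducible under wild inertia, and $I^\sigma$ acts on them by distinct characters \cite[1.14]{gkm}. Put
$$
J(y)=\int_0^y\dim\End_{I^x}(V)\,dx.
$$

\begin{lemma}\label{distance}
We have $J(\sigma)=d$. If $L'$ also has conductor $d$, and $\delta$ is the infimum of the $y>0$ such that $V$ and $V'$ are isomorphic on $I^y$, then $\Sw(L\otimes L'^{-1})=J(\delta)$.
\end{lemma}

\begin{proof}
The Plancherel formula gives $\chi_c(\AAA^1,\FF_L\otimes\FF_{L'}^\vee)=\chi_c(\AAA^1,L\otimes L'^{-1})$, that is,
$$
\Sw(V\otimes V'^\vee)=n^2-1+\Sw(L\otimes L'^{-1}).
$$
The Swan conductor is the integral over $y$ of the codimension of the $I^y$-invariants. Taking $L'=L$ gives $J(\sigma)=d$. By Clifford's theorem, the restrictions of $V$ and $V'$ to $I^y$ are either isomorphic or disjoint. Subtracting the formulas for $L'$ and for $L$ gives the second claim.
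\end{proof}

From now on we assume that $L$ is primitive, that $n\geq2$ and that the monodromy group $G$ of $\FF_L$ is finite. We leave aside the ranks covered by Lemma \ref{leading} and Proposition \ref{small2}, so we also assume that
\begin{equation}\label{large}
n=10\text{ or }n\geq16\ \text{ if }p=2,\qquad n\neq2,4\ \text{ if }p=3.
\end{equation}
Let $Z$ be the centre of $G$, and denote by a bar the image in $G/Z$. The image of $I$ is $P\rtimes\langle c\rangle$, where $P$ is the image of wild inertia, and we let $T$ be the image of $I^\sigma$. The conjugates of $P$ generate $G$. By (R1), $c$ acts on $T$ with eigenvalues of order $n_0$. If $Q>1$, then $T\subseteq[P,P]$ by the Hasse--Arf theorem.

The next two statements adapt to Airy sheaves the approach of \cite{ktgafa} to hypergeometric sheaves. The primitivity of $V$ goes back to \cite{such}.

\begin{lemma}\label{minimal}
An irreducible representation of $G$ of dimension $<n$, over an algebraically closed field of characteristic $\neq p$, is a linear sheaf. A non-trivial irreducible projective representation in characteristic $\neq p$, whose multiplier has order prime to $p$, has dimension $\geq n$.
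\end{lemma}

\begin{proof}
The slopes are at most $1+1/n$ and have denominator $<n$, so they are at most $1$. After a linear twist one of them is $<1$. Then $\chi_c>0$, so the twist is trivial. Since $\AAA^1_\F$ has cohomological dimension one, a projective representation as in the statement lifts to its fundamental group with the same bound on the slopes, and the same argument applies.
\end{proof}

\begin{proposition}\label{quasisimple}
The group $G$ has a quasisimple normal subgroup $S$ which is irreducible on $V$.
\end{proposition}

\begin{proof}
Write $\End V=1\oplus\Ad V$. As $L$ is primitive, $\Ad V$ contains no linear sheaf, so its constituents have dimension $\geq n$. Each has $\chi_c\leq0$ and the total is $0$, so each has $\chi_c=0$.

If $V$ were induced from a proper subgroup, the permutation representation on its cosets would be a sum of linear sheaves by Lemma \ref{minimal}, and these would occur in $\End V$. So $V$ is primitive. Let $R/Z$ be a minimal normal subgroup of $\bar G$. Then $V=V_1\otimes V_2$ projectively, where $R$ is irreducible on $V_1$ and scalar on $V_2$, and $\dim V_1>1$. Both $\Ad V_i$ lie in $\Ad V$, so $\dim V_2=1$.

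Suppose that $\bar R$ is elementary abelian, of order $r^{2m}=n^2$. Then $\End V$ is a sum of lines indexed by $\bar R$. If $r=p$, some non-trivial element of $\bar R$ is fixed by $P$. Its $G$-orbit defines an \'etale cover $Y\to\AAA^1$ and a rank one sheaf $N$ of order $p$ on $Y$ with $\chi_c(Y,N)=0$. This forces $Y\cong\AAA^1$, so $I$ is transitive on the orbit. Then $P$ acts trivially on it, the cover is trivial, and $\Ad V$ has a constituent of dimension one. This is a contradiction.

So $r\neq p$. If $G/R$ is a $p$-group, then $c\in R$ and $T=[T,c]\subseteq T\cap R\subseteq Z$, which is false. Otherwise Lemma \ref{minimal}, applied to $\bar R$, gives $2m\geq r^m$. Thus $G/R$ is a subgroup of $\mathrm{Sp}_2(2)$ or $\mathrm{Sp}_4(2)$ which is generated by $p$-elements and is not a $p$-group. By \eqref{large} we get $n=4$, $p=5$ and $G/R\subseteq A_6$. But no element of $A_6$ acts with order $4$ on a subgroup of order $5$.

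Hence $\bar R$ is a product of $k$ non-abelian simple groups, and $V=V_1\otimes\dots\otimes V_k$ with $n=n_1^k$. By Lemma \ref{minimal}, $G$ permutes the factors through a $p$-group defined by linear sheaves. Also $k(n_1^2-1)\geq n_1^k$ if $k>1$. This leaves $k=p=2$, or $k=p=3$ with $d=9$, and the latter is impossible in $\mathcal C$. If $k=2$, the sheaves $\Ad V_1$ and $\Ad V_2$ live on a double cover $\AAA^1\to\AAA^1$ and are translates of each other. They have $\chi_c=0$, so they have local constituents of slope $\leq1$, and these are common to both. Then $V$ is reducible on the inertia group of the cover. So it is isomorphic on $I$ to a non-trivial linear twist, contrary to Lemma \ref{distance}. Therefore $k=1$, and we take $S=[R,R]$.
\end{proof}

The irreducible representations of $G/S$ have dimension at most $|\mathrm{Out}(\bar S)|^{1/2}$, which is less than $n$ by the known minimal degrees \cite{atlas,tz,lubeck}. So they are linear sheaves, $G/S$ is an elementary abelian $p$-group, and $c\in S$. We record the following restrictions.
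\begin{enumerate}
\item[(a)] The character of $V$ takes values in $\mathbb Q(\zeta_{p^2})$.
\item[(b)] Either $p\nmid n+1$ or $n=p-1$.
\item[(c)] The order of $\bar c$ is a multiple of $n_0$. If $n_0>1$, then $\bar c$ normalizes the elementary abelian subgroup $\bar T$ of $\bar S$, of order at least $\#\Fp(\mu_{n_0})$.
\item[(d)] $V|_S$ has no trivial composition factor modulo a prime other than $p$.
\item[(e)] If $V|_S$ is orthogonal, then $p=2$ and $V|_S$ does not extend to an orthogonal representation of $G$.
\end{enumerate}
Here (a) follows from Chebotarev's theorem and (d) from Clifford's. For (e), note that $H^1_c(\AAA^1,\FF_L)=H^1(\AAA^1,\FF_L)$ has dimension one, so it has no symplectic form. Hence no linear twist of $V$ is orthogonal. If $p$ is odd and $V|_S$ is self-dual, some linear twist of $V$ is self-dual.

\begin{proposition}\label{list}
One of the following holds.
\begin{enumerate}
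\item $p$ is odd, $\bar S=\mathrm{PSp}_{2m}(q)$, and $V|_S$ is a Weil representation of degree $(q^m-1)/2$.
\item $S=\mathrm{PSU}_m(q)$ with $m$ odd, and $V|_S$ is the Weil representation of degree $(q^m-q)/(q+1)$.
\item $p=2$, $S=\mathrm{Sz}(q)$ and $n=(q-1)\sqrt{q/2}$.
\item $(p,n,S)$ is $(5,6,2.J_2)$, $(3,6,6.U_4(3))$, $(3,12,6.\mathrm{Suz})$, $(3,27,3.\Omega_7(3))$, $(2,24,2.\mathrm{Co}_1)$ or $(2,28,2.\mathrm{Ru})$.
\end{enumerate}
In the first three cases $q$ is a power of $p$.
\end{proposition}

\begin{proof}
Degrees, character fields, indicators and element orders of individual groups are taken from \cite{atlas}.

\emph{Lie type in characteristic $p$.} Let $d_0$ be the least degree of a non-trivial character of the simply connected group, given in \cite{tz,lubeck}. Unipotent characters extend to their stabilizers in the automorphism group \cite{malle}, and invariant characters extend over cyclic quotients. So Lemma \ref{minimal} gives $n\leq d_0$, with the following exceptions, which we treat first.

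For $\mathrm{SL}_2(2^f)$, and for $\mathrm{SU}_m(q)$ with $m\geq4$ even, the smallest unipotent character gives $n\leq d_0+1$. Here $d_0\equiv-1$ modulo $p$ contradicts (b), and the character of degree $d_0+1$ contradicts (d) at the primes dividing $q+1$. For $\Omega_8^+(3)$ we get $n\in\{260,300\}$, and for ${}^2F_4(2)'$ we get $n\in\{26,27\}$, contrary to (b) or (c). The groups $L_3(2)$, $A_6$ and $G_2(2)'$ with $p=2$ contradict \eqref{large}. We treat ${}^2G_2(3)'$ below, as $L_2(8)$.

Suppose $n=d_0$. For $L_m(q)$ with $m\geq3$, the character is the non-trivial constituent of the permutation character on points, contrary to (d). The exceptions $L_4(2)$ and $L_4(3)$ contradict (b). By (c) and the Borel--Tits theorem, $n_0$ divides the order of a proper parabolic subgroup. This fails for $\Omega^-_{2m}(q)$ and for all the exceptional types other than $\mathrm{Sz}(q)$. In the remaining types not in the statement, $n_0$ is as follows.
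$$
\begin{array}{l|l}
\mathrm{Sp}_{2m}(q),\ q\text{ even},\ m\geq2&(q^m-1)(q^{m-1}-1)/(q+1)\\
\Omega_{2m+1}(q),\ q>3\text{ odd},\ m\geq3&(q^{2m}-1)/(q^2-1)\\
\Omega^+_{2m}(q),\ q>3,\ m\geq4&(q^m-1)(q^{m-2}+1)/(q^2-1)\\
\Omega_{2m+1}(3),\ m\geq3;\ \ \Omega^+_{2m}(q),\ q\leq3,\ m\geq5&(q^m-1)(q^{m-1}-1)/(q^2-1)
\end{array}
$$
For $q=2$ the degree is odd, contrary to (b). Otherwise $n_0$ exceeds the bound $q^{m+1}/(q-1)$ for element orders \cite{gmps}, except in $\mathrm{Sp}_4(q)$, $\Omega_8^+(q)$ and $\Omega_7(3)$. These groups have no elements of order $(q-1)^2$, $(q^2+1)^2$ and $26$ respectively. For $\Omega_8^+(2)$, the character of degree $28$ contradicts (e).

If $n<d_0$, then $S$ is an exceptional cover. By \eqref{large} and (a), the possibilities are $2.F_4(2)$ in degree $52$, covers of $U_4(3)$ in degrees $6$ and $15$, and $3.\Omega_7(3)$ in degree $27$. The degrees $52$ and $15$ are excluded by (c) and by Lemma \ref{minimal} respectively.

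\emph{Lie type in characteristic $\neq p$.} Let $\mathbf G$ be the algebraic group. Lemma \ref{minimal}, applied to the adjoint module and its twists, gives $n\leq\dim\mathbf G$. The bound becomes $n\leq p\dim\mathbf G$ if $G$ induces non-algebraic automorphisms. Comparison with the minimal degrees leaves
\begin{gather*}
L_2(q)\ (q\leq9),\ L_3(4),\ L_4(2),\ U_3(3),\ U_4(3),\ U_m(2)\ (4\leq m\leq7),\ \mathrm{Sp}_6(2),\ \mathrm{Sp}_8(2),\\
\mathrm{PSp}_6(3),\ \Omega_8^+(2),\ G_2(3),\ G_2(4),\ \mathrm{Sz}(8),\ {}^3D_4(2),\ {}^2F_4(2)',\ F_4(2).
\end{gather*}
Apply the lemma again to the smallest modules in the defining characteristic whose multiplier is prime to $p$ (for $U_6(2)$, the exterior cube suffices). For $p=2$, no degree satisfying \eqref{large} survives. For odd $p$ there remain $n=4$ for $U_4(2)$ and $n=26$ for ${}^2F_4(2)'$, which contradict (a); $n=8$ for $\Omega_8^+(2)$, which contradicts (e); and $n\in\{6,8\}$ for $L_3(4)$ with $p=3$. In this last case $n=6$ by (b), and $S=6.L_3(4)$. Then $G=SZ$ has a representation of dimension $3$ in characteristic $2$, contrary to Lemma \ref{minimal}.

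\emph{Alternating groups.} We may assume $\bar S=A_m$ with $m=7$ or $m\geq9$, and then $n\leq m-1$. By (e) and \eqref{large}, only the covers of $A_7$ in degrees $4$ and $6$ remain. In degree $4$ we have $p=7$ by (a), contrary to (c). In degree $6$ we have $p=3$, and $3.A_7\subset\mathrm{SU}_3(5)$ contradicts Lemma \ref{minimal}.

\emph{Sporadic groups.} Here $n$ is at most the least degree of a non-linear character of $\mathrm{Aut}(\bar S)$. The candidates are the following.
$$
\begin{array}{l|l||l|l}
M_{11}&10&\mathrm{Co}_1&24,\ 276\\
M_{12}&10,\ 11,\ 12,\ 16&\mathrm{Suz}&12,\ 66,\ 78,\ 143\\
M_{22}&10,\ 21&\mathrm{Ru}&28,\ 378\\
M_{23},\mathrm{HS},\mathrm{McL}&22&\mathrm{O'N}&342,\ 495,\ 5643,\ 10944\\
M_{24},\mathrm{Co}_2,\mathrm{Co}_3&23&\mathrm{He};\ \mathrm{HN};\ \mathrm{Th};\ \mathrm{Ly}&51;\ 133;\ 248;\ 2480\\
J_1;\ J_4&56;\ 1333&\mathrm{Fi}_{22};\ \mathrm{Fi}_{23}&78;\ 782\\
J_2&6,\ 14,\ 21&\mathrm{Fi}_{24}'&783,\ 8671\\
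J_3&18,\ 85,\ 153&\mathbb B;\ \mathbb M&4371;\ 196883
\end{array}
$$
For odd $p$, the character is not orthogonal by (e). Apart from one character of $2.J_2$, it is then irrational, and (a) allows at most one value of $p$. Condition (c) leaves only $J_2$ and $\mathrm{Suz}$, and Lemma \ref{minimal} gives $n=6$ and $n=12$. For $p=2$, conditions (a)--(c) and \eqref{large} leave the degrees $24$, $28$ and $248$. The last one contradicts (e).
\end{proof}

Note that $p$ and $n$ determine which case of the proposition holds, except when $(p,n)=(3,6)$.

\section{The symplectic and unitary cases}

For the restrictions of Weil representations to parabolic subgroups we refer to \cite{gerardin}.

\begin{proposition}\label{symplectic}
In case \textup{(1)} of Proposition \ref{list}, $L=\LL_{\psi(f)}$ with $f$ of type \textup{(II)}.
\end{proposition}

\begin{proof}
Write $q^m=p^N$. The group $S$ and its field automorphisms lie in the image of $\mathrm{Sp}_{2N}(p)$ under a Weil representation of degree $n$. After a linear twist, $V$ therefore comes from a symplectic $\Fp$-local system $M$ of rank $2N$ without coinvariants.

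Let $E\subset M$ be a minimal non-zero $I$-stable isotropic subspace. The centre of the unipotent radical of its stabilizer has a fixed space of dimension $(p^{N-\dim E}-1)/2$ in $V$. Since $I$ is irreducible, $E$ is Lagrangian. So $P$ lies in $\Hom(M/E,E)=E\otimes E$, and it is elementary abelian.

The space of $I$-equivariant linear maps $E\to K^{sep}$ has a basis $t^{-\theta_i}e_i^*$, $i\in\mathbb Z/N$, with $e_i^*\in E^*\otimes\F$. Here $\theta_i\in(0,1)$, $(p^N-1)\theta_i\in\mathbb Z$ and $\theta_{i+1}\equiv p\theta_i$ modulo $1$. We claim that some $\theta_i$ equals $1/(p^N-1)$.

Over a tame extension of $K$, the action on $M$ is $g\mapsto1+(gX-X)$, where $X\in\Hom(M/E,E)\otimes K^{sep}$ solves Artin--Schreier equations of degree $\leq\sigma$. So the entries of $X$ have degree $\leq\sigma/p<1$. Composing with $(e,e')\mapsto e+Xe'$ and averaging over the tame group, we extend $t^{-\theta_i}e_i^*$ to an equivariant map on $M$ of degree $\leq\sigma/p-\theta_i$. Divide it by $t$ if $\theta_i<\sigma/p$. On $M/E$, the dual of $E$, there are equivariant maps of degrees $\theta_i-1$. In this way we get $2N$ maps $M\to K^{sep}$ with values of degree $\leq0$. Their determinant has degree
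$$
D=-N-\#\{i:\theta_i<\sigma/p\}.
$$
The lattice they span extends the vector bundle $M^\vee\otimes\mathcal O_{\AAA^1}$ to a bundle of degree $D$ on $\mathbb P^1$. A global section is an equivariant map from $M$ to the bounded functions on a finite \'etale cover of $\AAA^1$. Such functions are constant, so the map factors through the coinvariants and vanishes. By Riemann--Roch $D\leq-2N$, so $\theta_i<\sigma/p$ for all $i$. Some $\theta_i$ exceeds $1/p$, and then $\theta_{i+1}=p\theta_i-1<\sigma-1=2/(p^N-1)$. This proves the claim.

It follows that the tame characters in the dual of $P$ are among those of the numbers $(p^i+p^{i'})/(p^N-1)$, with $0\leq i,i'<N$. The same is true for every $L'$ of type (II) and degree $d$, since it has finite monodromy (see the proof of Theorem \ref{main}) and is primitive because $p\nmid n$. Choose such an $L'$ with $j=\Sw(L\otimes L'^{-1})$ minimal, so that $j<d$, and suppose $j>0$. By Lemma \ref{distance}, $j/n$ is a break of the joint image of $I$ on $V\oplus V'$. Also $j$ is the conductor of the character $V_0/V_0'$, which has order $p$ on wild inertia. So $p\nmid j$, and $2j\equiv p^i+p^{i'}$ modulo $p^N-1$ by (R1). Both sides lie between $2$ and $p^N-1$, so $j=(p^e+1)/2$ for some $e$. Adding a multiple of $x^j$ to $L'$ lowers $j$, a contradiction.
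\end{proof}

\begin{proposition}\label{unitary}
In case \textup{(2)} of Proposition \ref{list}, with $(p,n)\neq(3,6)$, we have $L=\LL_{\psi(f)}$ with $f$ of type \textup{(III)}.
\end{proposition}

\begin{proof}
Put $q=p^e$, $m=2h+1$ and $N=2he$. Then $d=1+qn_0$ and $(q+1)n_0=p^N-1$.

\emph{Step 1: the inertia group.} By the Borel--Tits theorem, $I$ stabilizes a non-zero isotropic subspace. As before, it has dimension $h$. Let $U$ be the unipotent radical of its stabilizer, and put $E=U/Z(U)\cong\F_{q^2}^h$. The $n_0$ characters of $Z(U)$ in $V$ correspond to the $\mu_{q+1}$-orbits of non-zero linear forms $E\to\F_{q^2}$. On each eigenspace $U$ acts through the Heisenberg group of the corresponding quotient of $E$.

The group $I$ is transitive on these orbits, so $P$ fixes each of them. Hence $\bar P\subseteq U$, unless $h=1$, $p=2$ and $P$ contains \emph{outer} elements, acting on $E$ as $x\mapsto\zeta x^q$. Moreover $c$ acts on $E$ as an element $\gamma\in\F_{q^{2h}}^\times$ which generates this group modulo $\mu_{q+1}$. So $E$ is irreducible over $\Fp$ under $c$, unless $h=1$, $p=2$ and $\gamma\in\Fq$. The presence of outer elements also forces $\gamma\in\Fq$.

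Suppose that we are in this exceptional case, so that $q\geq8$ by \eqref{large}. Then $\End V_0$ is a sum of lines indexed by $E$, which $I_0$ permutes in orbits of length at most two. Its slopes with respect to $t^{1/n_0}$ lie in $\frac12\mathbb Z$ and are at most $q-1+1/q$, so they are at most $q-1=n_0$. Thus $I^{1+}$ maps into $Z(U)$ modulo scalars. By (R1), the image of $I^1$ is central in that of $I$ modulo $Z(U)Z$. If there were outer elements, $I^1$ would contain one, because $G/S$ is defined by linear sheaves. But an outer element fixes only $q$ elements of $E$, whereas the image of $\bar P\cap U$ in $E$ has at least $q^2/2$. So there are none, and the slopes are integers. By Lemma \ref{distance} their mean on $\Ad V_0$ is $d/(q+1)>q-2$. Hence $I^1$ has a non-zero image in $E$, fixed by $c$, which is absurd.

After a linear twist we may now assume $G=S$, and we have $P=U$. The quotient $E$ has a single break $\tau$. The dimension of $\End_{I^y}V$ is $n_0$ for $y\leq\tau$ and $n_0q^2$ for $\tau<y\leq\sigma$. So Lemma \ref{distance} gives $n_0\tau=d/(q+1)$.

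\emph{Step 2: the extension with group $E$.} Let $v^{p^N-1}=t$, and measure degrees and breaks with respect to $v$. Over $K(v)$ the extension with group $E$ is given by $\Fr x-x=w$. Here $w\in E\otimes\F[v]$ has degree $d$ and only exponents prime to $p$. By equivariance $w=\sum_{0\leq i<N}w_iv^{d_i}$, where $d_i\equiv p^id$ modulo $p^N-1$, and $w_i$ lies in the $i$-th eigenline $E_i$ of $c$. Explicitly, $d_i=p^i+r_in_0$, where $r_i$ is the least positive residue of $-p^i$ modulo $q+1$. Let $\iota\in[0,2e)$ be the residue of $i$ modulo $2e$. For $i\neq0$, the condition $p\nmid d_i$ means that $1\leq\iota\leq e$, and then $r_i=q+1-p^\iota$. We claim that $w_i=0$ for all $i\neq0$.

The computation that follows is a special case of Abrashkin's description of the ramification filtration \cite{abrashkin}. We include it in order to cover $p=2$. The representation $V_0$ of $U$ factors through the group $E\times\Fp$ defined by a bilinear cocycle
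$$
b(x,y)=\mathrm{Tr}_{\F_{q^2}/\Fp}\bigl(\kappa\,l(x)l(y)^q\bigr),\qquad\kappa\notin\Fq,
$$
where $l$ is a non-zero linear form. Put $[x,y]=b(x,y)-b(y,x)$. The form $b$ vanishes on $E_i\times E_{i'}$ unless $i'-i\equiv e$ modulo $2e$, and in that case $[E_i,E_{i'}]\neq0$. The second layer of the extension is $z^p-z=b(w,x)+g$, where $g\in\F[v]$ has only exponents prime to $p$. Let a dot denote $v\,d/dv$, and for large $j_0$ put
$$
\Lambda=\dot g-b(w,\dot w)+\sum_{j=1}^{j_0}[\dot w,\Fr^{-j}w].
$$

Suppose that $D=\deg\Lambda$ exceeds $(p^N-1)\sigma=p^N+1/q$, which bounds the breaks. Replace $v$ by $v(1+\varepsilon)$ with $\deg\varepsilon\leq-D$. The increment of $w$ is $\delta w=\varepsilon\dot w+O(\varepsilon^2v^d)$, and that of $x$ is $\delta x=-\sum_{j\geq0}\Fr^j\delta w$. The term $b(w,\Fr^j\delta w)$ is Artin--Schreier equivalent to $b(\Fr^{-j}w,\delta w)$. Also $x=\sum_{j=1}^{j_0}\Fr^{-j}w$ up to terms of arbitrarily small degree. Since $D>d$ and $\deg g\leq\max(D,2d)<2D$, the increment of $b(w,x)+g$ is equivalent to $\varepsilon\Lambda$ plus terms of negative degree. So the extension does not split over the disc, contrary to (R2). We conclude that $\deg\Lambda\leq p^N+1/q$.

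Now suppose that $w_i\neq0$ for some $i\neq0$, and choose it with $\iota$ maximal. A pair of components $(w_{i_1},w_{i_2})$ contributes to $\Lambda$ the exponents $d_{i_1}+d_{i_2}/p^j$ with $j\equiv e+\iota_2-\iota_1$ modulo $2e$. If $\iota<e$, the exponents with denominator $p^{e-\iota}$ come only from pairs with $\iota_1=\iota$ and $i_2=0$, and they are distinct. So $\Lambda$ has a term of degree
$$
d_i+d/p^{e-\iota}=p^N-1+p^i+p^{\iota-e}>p^N+1/q.
$$
If $\iota=e$, consider the exponent $d_i+d=p^N+p^i$. It is divisible by $p$, so it does not occur in $\dot g$. Its coefficient in $\Lambda$ is $-d_ib(w_0,w_i)-d\,b(w_i,w_0)=d[w_0,w_i]\neq0$. Both cases are impossible, and the claim follows.

\emph{Step 3: comparison with type \textup{(III)}.} Since $Z(U)=[U,U]$, the tame characters in its dual are among those of $(p^i+p^{i'})/(p^N-1)$, with $i'-i\equiv e$ modulo $2e$. Suppose that $s\leq d/q$ is a positive integer prime to $p$ and that $s/n_0$ has one of these characters. Then $(q+1)s=p^i+p^{i'}$, so
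\begin{equation}\label{exponent}
s=\frac{q^a+1}{q+1}\ \text{ with $a<2h$ odd, and in particular }s<\frac d{q+1}.
\end{equation}

Every $L'$ of type (III) and degree $d$ has finite monodromy (see the proof of Theorem \ref{main}). It is primitive, as $\Delta_aL'$ has a term of degree $d-q$ for $a\neq0$. So Steps 1 and 2 apply to it. Take first $L'=\LL_{\psi(\alpha x^d)}$. Tame inertia acts on $E$ with the same eigenvalues for $L$ and $L'$. After an automorphism of $S$, which preserves $V$, the two actions coincide. Varying $\alpha$ rescales $t$, so by Step 2 we can also arrange that $w=w'$. After conjugation, the two homomorphisms $I\to S$ then agree modulo $Z(U)$. So $V_0'=V_0\otimes\eta$, where $\eta$ comes from an equivariant homomorphism $I_0\to Z(U)$. By \eqref{exponent} and Lemma \ref{distance}, $\Sw(L\otimes L'^{-1})<d/(q+1)$.

Finally, choose $L'$ of type (III) and degree $d$ with $j=\Sw(L\otimes L'^{-1})$ minimal, and suppose $j>0$. Then $\delta=j/n_0<\tau$, so $V_0$ and $V_0'$ are isomorphic and irreducible on $I^\tau$. Hence $V_0'=V_0\otimes\eta$ with $\eta$ of conductor $j$. Wild inertia has the same image as $I^\tau$ on both, and the scalars in this image form $\mu_p$. So $p\nmid j$. The number $\delta$ is a break of the joint image of wild inertia in $U\times U$, but not of its image in $E\times E$. Thus \eqref{exponent} holds for $s=j$, and adding a multiple of $x^j$ to $L'$ lowers $j$. This contradiction shows that $L=L'$.
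\end{proof}

\section{The remaining cases and the classification}

\begin{lemma}\label{galois}
If $L^p$ is non-trivial and the character of $V|_S$ takes values in $\mathbb Q(\zeta_p)$, then $\Delta_aL=L^p$ for some $a\neq0$.
\end{lemma}

\begin{proof}
The automorphism $\zeta_{p^2}\mapsto\zeta_{p^2}^{1+p}$ takes $\FF_L$ to $\FF_{L^{1+p}}$ and fixes $V|_S$. So these sheaves differ by a character of $G/S$, which is linear. Hence $L^{1+p}$ is a translate of $L$.
\end{proof}

\begin{proposition}\label{sporadic}
If $(p,n)$ is $(3,6)$, $(5,6)$ or $(3,12)$, then $L=\LL_{\psi(f)}$ with $f$ of type \textup{(V)}, \textup{(VI)} or \textup{(VII)} respectively. If $(p,n)=(2,24)$, then $L$ is as in Proposition \ref{exist2}.
\end{proposition}

\begin{proof}
Let $(p,n)=(2,24)$. Then $V|_S$ is orthogonal with rational character. By (e), $V$ is not self-dual, so $L^2$ is non-trivial. Apply Lemma \ref{galois} and Proposition \ref{small2}.

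Let $(p,n)=(3,6)$. For both possible groups the character lies in $\mathbb Q(\zeta_3)$, so $a_0=0$ by Lemma \ref{galois} and Proposition \ref{small3}. Then $a_5=0$ by Lemma \ref{leading}, and a translation removes $a_4$.

Let $(p,n)=(5,6)$. After a linear twist $G=2.J_2$, and $P=T$ is a Sylow subgroup, of order $25$. The same holds for $L'=\LL_{\psi(a_7x^7)}$ by \cite{krl}. As in Proposition \ref{symplectic}, $j=\Sw(L\otimes L'^{-1})<7$ is either $0$ or prime to $5$ and $6$. So $j\leq1$.

Let $(p,n)=(3,12)$. By Lemma \ref{galois} and Proposition \ref{small3}, we may assume $a_0=0$, and it suffices to find $a\neq0$ with $\Delta_aL$ linear. Normalize $a_{13}=1$. By Lemma \ref{leading}, $a_8=0$ and $a_{11}\neq0$. The coefficient of $x^{10}$ in $\Delta_aL$ is $a^3-a_{11}a$, so $\Delta_aL$ has conductor $10$ for general $a$. Now fix $a$ with $a^2=a_{11}$, and put $\rho=a_7+a^6$. The relation in Lemma \ref{leading} reads $a_5=a^2a_7+a^{-2/3}$. Expanding, we find that $f(x+a)-f(x)$ is equivalent to
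$$
a^3\rho x^4+\bigl(a^5\rho+(a\rho)^{1/3}\bigr)x^2.
$$
Suppose $\rho\neq0$. We apply Lemma \ref{distance} to the translates of $L$. For a general translate $\delta=1$, so $J(1)=10$. For the translate by $a$ we have $J(\delta)=4$ and $\delta<1$. So $V_0|_{I^1}$ is invariant under a non-trivial linear twist, and is a sum of three distinct characters. Then $\dim\End_{I^y}V$ is $4$ or $12$ for $y\leq1$. Since $J(1)=10$, it changes at $y=1/4$, and hence $\delta=1/2$.

The element $c^4$ preserves the three eigenlines of $I^1$ in $V_0$, and $P$ permutes them transitively. The ratios of its eigenvalues are eigenvalues of elements of $P$, so they are $1$. Thus $\bar c$ has order $4$ in $\mathrm{Suz}$. As $c^2$ has trace zero, $\bar c^2$ is in class $2B$ and $\bar c$ in class $4D$. Their centralizers are $(2^2\times L_3(4)){:}2$ and a group of order $288$ \cite{atlas}.

By (R1), the break $1$ gives an element $g\in\bar P$ of order $3$ fixed by $\bar c$. The break $1/2$ shows that $\bar c$ acts non-trivially on the centralizer of $\bar c^2$ in $\bar P$. But $g$ lies in a unique Sylow $3$-subgroup of $L_3(4)$, and $\bar c$ centralizes it because $9$ divides $288$. This contradiction shows that $\rho=0$.
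\end{proof}

\begin{proposition}\label{excluded}
The groups $\mathrm{Sz}(q)$, $2.\mathrm{Ru}$ and $3.\Omega_7(3)$ do not occur.
\end{proposition}

\begin{proof}
Let $S=\mathrm{Sz}(q)$. After a linear twist $G=S$. If $U$ is the Sylow $2$-subgroup containing $P$, then $c$ is irreducible on $Z(U)$ and on $U/Z(U)$. As $P$ is not abelian, $P=U$, and there are just two breaks $\tau<\sigma$. From $J(\sigma)=d$ we get $J(\tau)=d/(Q+1)>1$. The elements of order $4$ have non-real traces, so $V$ is not self-dual on $I^\tau$. Since $V^\vee$ corresponds to $L^{-1}$, Lemma \ref{distance} gives $\Sw(L^2)>1$. This is impossible in $\mathcal C$.

Let $S=2.\mathrm{Ru}$. Then $\bar c$ has order $7$. By inspection of the maximal subgroups of $\mathrm{Ru}$ of order divisible by $7$, the group $\bar P$ is abelian or lies in $2^{3+8}$ or $2^2\times2^{3+3}$. So its Frattini subgroup has order at most $8$. It contains $\bar T$, so it equals $\bar T$. Therefore $\End V_0$ is the sum of a group of $16$ characters $\eta$ of $I_0$ of order at most $2$. Their conductors $s_\eta$ are at most $7$, and odd for $\eta\neq1$. From $J(\sigma)=29$ we get $\sum s_\eta=87$. So the number of $\eta$ with $s_\eta=7$ is positive and at most $12$. Such an $\eta$ agrees with a non-trivial linear sheaf on $I^y$ for $y>5/7$. By Lemma \ref{distance}, for some $a\neq0$,
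$$
\Sw(\Delta_aL)\leq J(5/7)=\sum_\eta\max(5-s_\eta,0)\leq80-87+24=17.
$$
But $a_{23}=0$ by Lemma \ref{leading}, so $x^{21}$ has coefficient $a_{29}a^8\neq0$ in $\Delta_aL$.

Let $S=3.\Omega_7(3)$, so that $\bar G=\Omega_7(3)$. Let $\chi$ be the character of $V$. A non-trivial $3$-element $g\in\bar G$ with $\chi(g)\neq0$ either has $|\chi(g)|=9$ and a fixed space of dimension $5$ in $\F_3^7$, or has $|\chi(g)|=3$ and a fixed space of dimension at least $3$. (See \cite{atlas}. These values can also be computed in the preimage of $3^5{:}U_4(2)$, which acts monomially on the $27$ weights of $E_6$.) So every $3$-element fixes at least $(3|\chi(g)|^2-1)/2$ of the $1093$ points of $\mathbb P^6(\F_3)$. Hence the number $o(y)$ of orbits of $I^y$ on these points is at least $(3\dim\End_{I^y}V-1)/2$, strictly for small $y>0$. The corresponding \'etale cover $Y$ of $\AAA^1$ satisfies
$$
\chi_c(Y)=-\frac{1093}{27}+\int_0^\sigma o(y)\,dy>-\frac{1093}{27}+42-\frac{14}{27}=1.
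$$
On the other hand, $Y$ has three components. It has at least five points at infinity, because $I$ lies in a parabolic subgroup and these have at least five orbits. So $\chi_c(Y)\leq6-5=1$, a contradiction.
\end{proof}

We can now put everything together.

\begin{thm}\label{main}
Let $p$ be any prime, and let $f\in\F[x]$ have degree $d\geq2$ prime to $p$. The sheaf $\FF_f$ has finite geometric monodromy if and only if $f$ is equivalent to $g(A(x)+c)$, where $A\neq0$ is additive, $c\in\F$ and $g$ is of one of the types \textup{(I)--(VIII)}.
\end{thm}

\begin{proof}
For sufficiency we may take $f=g$, by Lemma \ref{descent}. In type (I) the sums are quadratic Gauss sums, so the curves are supersingular \cite{gv}. In types (II) and (III), the substitutions $x\mapsto x^2$ and $x\mapsto x^{q+1}$ show that the curves are covered by curves of type (I). Types (IV), (V) and (VI) are treated in \cite[Theorem 1]{sz}, \cite[Theorem 11.2.3]{ktbook} and \cite{krl}, and type (VII) in Proposition \ref{exist3}. By \eqref{witt} we have $\WW(x^2+x)=\psi(x^3+x)$. So type (VIII) is, up to a linear twist, the pull-back by $x^2+x$ of the sheaf in Proposition \ref{exist2}.

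Conversely, suppose that $\FF_f$ has finite monodromy. By Lemma \ref{descent}, $\LL_{\psi(f)}=A^*L$ for a primitive $L\in\mathcal C$ such that $\FF_L$ has finite monodromy. Let $n$ be the rank of $\FF_L$. If $p$ is odd and $n=1$, then $L$ is of type (I). If $p=3$, Lemma \ref{leading} excludes $n=2$, and shows that for $n=4$ a translate of $L$ is of type (II). The other ranks outside \eqref{large} are covered by Lemma \ref{leading} and Proposition \ref{small2}. Those satisfying \eqref{large} are covered by Propositions \ref{list}--\ref{excluded}.

This proves the theorem, except when $p=2$ and $L$ has order $4$. In that case $L$ is either $\WW(a_0x)$ times a sheaf of type (I), or the sheaf of Proposition \ref{exist2}. In the first case $f$ is equivalent to a polynomial of type (I), by \eqref{witt}. In the second, $A^*L^2=\LL_{\psi(A(x))}$ is trivial, so $A=A_1^2+A_1$ with $A_1$ additive, and we obtain type (VIII).
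\end{proof}

\begin{cor}
Let $a\neq0$. For $f$ of type \textup{(VII)}, the monodromy group of $\FF_f$ has derived group $6.\mathrm{Suz}$. For $f$ of type \textup{(VIII)}, the sheaf $\FF_f$ is induced from a sheaf of rank $24$ whose monodromy group has derived group $2.\mathrm{Co}_1$.
\end{cor}

\begin{proof}
The sheaves of Propositions \ref{exist3} and \ref{exist2} have the form \eqref{special}. For $x_0\neq0$, the sheaf $\Delta_{x_0}L$ is linear and non-trivial if $A(x_0)=0$, and it has conductor $10$ or $17$ respectively otherwise. So they are primitive, and Proposition \ref{list} applies with $n=12$ and $n=24$.
\end{proof}

\begin{rmk}
We have not classified the Airy sheaves attached to arbitrary Witt vectors. Further groups occur there: the Witt vector $(x^5,x^{15})$ gives $\mathrm{Sz}(8)$ \cite{aknot}. Our exclusion of $2.\mathrm{Ru}$ also uses that $L^2$ is linear, and we do not know whether this group occurs outside $\mathcal C$.
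\end{rmk}

\end{document}
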